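\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\CC{\mathbb{C}}\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}\def\cI{\mathcal{I}}\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}\def\cB{\mathcal{B}}
\def\GQ{G\hspace{-0.2mm}Q}\def\eps{\varepsilon}
\def\Up{\mathsf{Up}}\def\Step{\mathsf{Step}}\def\Jump{\mathsf{Jump}}\def\Path{\mathsf{Path}}
\def\wt{\operatorname{wt}}\def\dv{\operatorname{div}}\def\ad{\operatorname{ad}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}
\title{Multiplying Schubert classes in the quantum $K$-theory\\ of the Lagrangian Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
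\maketitle

\begin{abstract}
We prove a cancellation-free Littlewood--Richardson rule for the torus-equivariant quantum $K$-theory of the Lagrangian Grassmannian. It expresses every Schubert structure constant, in every degree, as a weighted count of sequences of labeled arc diagrams. The structure constants of the $K$-theoretic Schur $Q$-functions are the non-equivariant, degree zero case. The same rule multiplies any two Lagrangian Schubert classes in the $K$-homology of the affine Grassmannian, and hence in the equivariant quantum $K$-theory of the complete symplectic flag variety.
\end{abstract}

\section{Introduction}

This article gives a positive formula for all products of Schubert classes in the equivariant quantum $K$-theory of the Lagrangian Grassmannian. The problem extends a question about the \emph{$K$-theoretic Schur $Q$-functions} of Ikeda and Naruse \cite{IN}, which we recall first.

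For a strict partition $\lambda$, the power series $\GQ_\lambda$ is the generating function for set-valued shifted tableaux of shape $\lambda$, with a parameter $\beta$ recording extra entries. There are integers $b^\lambda_{\mu\nu}$ such that
\[ \GQ_\mu\GQ_\nu=\sum_\lambda b^\lambda_{\mu\nu}\,\beta^{|\lambda|-|\mu|-|\nu|}\GQ_\lambda. \]
Chiu and Marberg \cite[\S7]{CM} discuss two problems about this expansion: to show that it is finite, and to find a Littlewood--Richardson rule for it. Lewis and Marberg \cite{LM} solved the first. Toward the second, the literature contains a Pieri rule \cite{BR} and conjectures for some further cases \cite{AHHP}. Full rules are known for the $K$-theory of ordinary and maximal orthogonal Grassmannians \cite{Buch,CTY}.

At $\beta=-1$, the series $\GQ_\lambda$ with $\lambda_1\le n$ represents the Schubert class $\cO^\lambda$ in the $K$-theory of the Grassmannian $X$ of Lagrangian subspaces of $\CC^{2n}$, and the other $\GQ_\lambda$ represent zero \cite[Cor.~8.1]{IN}. Let $T$ be a maximal torus of $Sp_{2n}$. The \emph{equivariant quantum $K$-theory ring} $QK_T(X)$ deforms the product of these classes to
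\[ \cO^\mu\star\cO^\nu=\sum_{\lambda}\sum_{d\ge0}N^{\lambda,d}_{\mu\nu}\,q^d\,\cO^\lambda. \]
Here $N^{\lambda,d}_{\mu\nu}$ is a virtual character of $T$, defined using rational curves in $X$. We write $z^\gamma$ for the character of weight $-\gamma$.

The ring $QK_T(X)$ has a Chevalley formula \cite{BCMP1} and a non-equivariant Pieri rule \cite{BCP}. Its structure constants were conjectured to alternate in sign \cite[Conj.~2.2]{BCMP1}. The non-equivariant form of this conjecture is proved in \cite{BCMP3} for minuscule varieties and quadrics, but $X$ is neither when $n\geq 3$. Explicit formulas with cancellation for ordinary Grassmannians appear in \cite{GKM}.

Our formula uses \emph{states}, which are symmetric arc diagrams on $2n$ points with labeled arcs. Section~\ref{path-sect} defines a state $x_{\lambda,d}$ and three kinds of weighted moves. A \emph{path} is a sequence of moves that removes all the points, and it outputs two strict partitions. Let $\Path(x;\mu,\nu)$ be the finite set of paths from $x$ with output $(\mu,\nu)$.

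\begin{theorem}\label{main-thm}
Let $\lambda,\mu,\nu$ be strict partitions with parts at most $n$. If $d>n-\ell(\lambda)$ then $N^{\lambda,d}_{\mu\nu}=0$. Otherwise
\[ (-1)^{|\lambda|+(n+1)d-|\mu|-|\nu|}\,N^{\lambda,d}_{\mu\nu}=\sum_{\Pi\in\Path(x_{\lambda,d};\mu,\nu)}\wt(\Pi). \]
Each weight has the form $z^\gamma\prod_\alpha(z^\alpha-1)$, where $\gamma$ is a nonnegative integer combination of simple roots and each $\alpha$ is a positive root.
\end{theorem}

For example, when $n=2$ and all characters are set to $1$, the theorem gives $\cO^{(1)}\star\cO^{(1)}=2\cO^{(2)}-\cO^{(2,1)}-q+q\cO^{(1)}$. Example~\ref{main-ex} works through an equivariant computation.

\begin{corollary}
The left side in Theorem~\ref{main-thm} is a polynomial with nonnegative integer coefficients in the elements $z^\alpha-1$ for simple roots $\alpha$. Its non-equivariant value is the number of paths whose weight has no factor $z^\alpha-1$. When $d=0$ this number is $b^\lambda_{\mu\nu}$.
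\end{corollary}

\begin{proof}
Each $z^\gamma$ and each $z^\alpha-1$ is such a polynomial. The other claims follow on setting all characters to $1$.
\end{proof}

The rule also applies beyond Grassmannians. With other starting states it multiplies any two classes pulled back from $X$ in the equivariant quantum $K$-theory of the complete symplectic flag variety (Corollary~\ref{flag-cor}).

To prove the theorem, we attach to each state a Borel orbit in $X\times X$ and a fractional divisor, and we follow the resulting $K$-theory class as the divisor moves. Several earlier ideas enter. The classes are, up to a rounding convention, specializations of the twisted motivic Chern classes of Koncki and Weber, who study wall-crossing for Schubert varieties \cite{KW1,KW2}; compare also \cite{LP}. Their behavior under simple reflections is modeled on the Hecke module of Lusztig and Vogan \cite{LV}. Deforming a parameter across walls is a technique from the theory of real groups \cite{ALTV,DV}. Sweeping a variety by a root subgroup and cutting it back down follows Vakil \cite{Vakil}. The main work specific to the Lagrangian case is Lemma~\ref{long-lem}, which accounts for walls that contribute in codimension greater than one.

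Section~\ref{prelim-sect} collects background, and Section~\ref{path-sect} states the rule. Section~\ref{class-sect} constructs the classes. Theorem~\ref{main-thm} is proved in Section~\ref{exp-sect}. Section~\ref{aff-sect} treats the affine Grassmannian and the flag variety.

\section{Preliminaries}\label{prelim-sect}

For $p\in[2n]:=\{1,\dots,2n\}$ let $\bar p:=2n+1-p$. Give $\CC^{2n}$ a basis $v_1,\dots,v_{2n}$ and a symplectic form $\omega$ that pairs $v_p$ only with $v_{\bar p}$. Let $F_p$ be the span of $v_1,\dots,v_p$. Let $B$, $B^-$, $T$ be the upper triangular, lower triangular, and diagonal subgroups of $G=Sp_{2n}$.

Write $e_p=-e_{\bar p}$ for the weight of $v_p$, and set $z_p:=z^{e_p}$. The simple roots are $\alpha_i=e_i-e_{i+1}$ for $i\in[n]$, so that $\alpha_n=2e_n$. Let $s_i$ and $P_i$ be the corresponding reflections and minimal parabolic subgroups. We allow rational exponents in $z^\gamma$, and write $\{m\}:=m-\lfloor m\rfloor$. On the $T$-equivariant $K$-theory of a $G$-variety, define
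\begin{equation}\label{R-eq}
R_i^m(g):=\frac{s_i(g)-z^{(1-\{m\})\alpha_i}g}{1-z^{\alpha_i}}\qquad(m\in\QQ).
\end{equation}
Then $\pi_i:=R_i^0$ is the Demazure operator. The operator $R_i^m$ is right continuous in $m$, and its left limit at an integer is $\pi_i-1$.

For $J\subset[2n]$ with $J\cap\bar J=\varnothing$, let $V_J$ be the span of the $v_p$ with $p\in J$. Let $J(\lambda)$ be the $n$-element set of this kind whose elements greater than $n$ are the numbers $n+\lambda_j$. Then $\cO^\lambda$ is the class of $\overline{B^-V_{J(\lambda)}}$. The cell $C_\lambda:=BV_{J(\lambda)}$ has dimension $|\lambda|$. Let $\cI_\lambda$ be the class of the ideal sheaf of the boundary in $\overline{C_\lambda}$.

We use two standard facts; see \cite{Brion}. First, $\chi(\cO^\mu\cI_\lambda)=\delta_{\mu\lambda}$. Second, $\cI_\lambda$ is the pushforward of $\cO(-\partial)$ from a Bott--Samelson resolution with boundary $\partial$. Equivalently, $\cI_{\lambda^+}=(\pi_i-1)\cI_\lambda$ when $J(\lambda^+)=s_iJ(\lambda)$ and $|\lambda^+|=|\lambda|+1$.

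Let $W_d$ be the variety of tuples $(K,L,L',L'')$ with $L,L',L''\in X$ and $K\subseteq L\cap L'\cap L''$ of dimension $\max(n-d,0)$. Let $\psi$ be the operator on $K_T(X)$ given by the correspondence of triples $(L,K,L')$ with $K\subseteq L\cap L'$ of dimension $n-1$. The next result combines \cite[Prop.~3.2]{BCMP1} with the ``quantum equals classical'' theorem of \cite{BM,CP}, in the form \cite[Thm.~5.1]{BCMP2}.

\begin{theorem}[See \cite{BCMP1,BCMP2}]\label{qc-thm}
With the second term omitted when $d=0$,
\[ N^{\lambda,d}_{\mu\nu}=\chi(W_d,\cO^\mu\boxtimes\cO^\nu\boxtimes\cI_\lambda)-\chi(W_{d-1},\cO^\mu\boxtimes\cO^\nu\boxtimes\psi\cI_\lambda). \]
\end{theorem}

We refer to \cite{KM} for Kawamata log terminal (klt) pairs. On a smooth variety, a simple normal crossing divisor with coefficients in $[0,1)$ is klt.

\begin{lemma}\label{klt-lem}
Let $g:E'\to E$ be a map of smooth projective varieties that is generically the quotient by a finite group $\Gamma$ acting on $E'$. Suppose $\Theta\geq 0$, the pair $(E,\Theta)$ is klt, and $g^*\Theta$ has simple normal crossing support. Then $\bigl(Rg_*\cO(\lfloor g^*\Theta\rfloor)\bigr)^\Gamma=\cO_E$.
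\end{lemma}

\begin{proof}
By duality, we must show that the invariant part of $Rg_*\omega_{E'}(-\lfloor g^*\Theta\rfloor)$ is $\omega_E$. The higher direct images are zero by relative Kawamata--Viehweg vanishing. An invariant local section is a rational top form $\eta$ on $E$ with $\operatorname{ord}_D(g^*\eta)+1>\operatorname{ord}_D(g^*\Theta)$ for all prime divisors $D\subset E'$. For the non-exceptional $D$, these inequalities say that $\eta$ is regular. The klt condition then gives the remaining inequalities.
\end{proof}

\section{Weighted paths}\label{path-sect}

A \emph{diagram} consists of disjoint pairs $(p,p')$ with $p<p'$ in $[2n]$, called \emph{arcs}, and a \emph{mark} $\bullet$, $\circ$, $+$, or $-$ at every other position. We require symmetry under $p\mapsto\bar p$, which exchanges $\bullet$ with $\circ$ and $+$ with $-$. Every change to a diagram is understood to be made symmetrically.

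The \emph{root} of $(p,p')$ is $e_p-e_{p'}$. The arc is \emph{long} if $p'=\bar p$ and \emph{short} otherwise. If $p$ lies on an arc, let $\sigma(p)$ be the other endpoint. Set $\sigma(p)=-\infty$, $+\infty$, or $p$ when $p$ has mark $\bullet$, $\circ$, or $\pm$, respectively.

Our numbers lie in an ordered field obtained from $\QQ$ by adjoining positive infinitesimals one at a time, each smaller than all positive numbers available before it. In a finite computation they can be replaced by rapidly decreasing rational numbers. We start with two infinitesimals $c\gg\eps$.

A \emph{state} is a diagram, together with a current value of $c$ and a \emph{weight} $t=\sum_{p\le n}t_pe_p$. With $t_{\bar p}:=-t_p$, we require
\[ t_p=-c,\ c,\ \eps,\ -\eps\quad\text{at the marks }\bullet,\ \circ,\ +,\ -\text{ respectively}, \]
and $t_{p'}=-t_p$ on each arc $(p,p')$. We call $t_p$ the \emph{label} of this arc. Adding the root of an arc to $t$ gives the same state. Thus labels are taken modulo $1$ on short arcs and modulo $2$ on long arcs.

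If $\alpha$ is the root of a specified arc in $x$, let $x(r)$ be the state in which that arc is relabeled $c+r$ if it is short and $c+2r$ if it is long. The weights of $x(r)$ and $x(0)$ differ by $r\alpha$.

A state is \emph{generic} if $\pm c$, $\pm\eps$, and the labels and their negatives are distinct modulo $\ZZ$, where mirror arcs are counted once. Every state $x$ has a generic \emph{perturbation} $x^*$, defined as follows. List the arcs $(p,p')$ with $p\le\overline{p'}$ by increasing $p'-p$, breaking ties by $p$. Take a new infinitesimal $\delta$. Replace $c$ by $c-\delta$, and add $-\delta+\delta^{j+1}$ to the label of the $j$th arc.

For $d\le n-\ell(\lambda)$, the state $x_{\lambda,d}$ has long arcs labeled $-c$ beginning at the $d$ smallest elements of $J(\lambda)$, and marks $\bullet$ at the other elements of $J(\lambda)$.

\medskip\noindent\textbf{Steps.}
For $i\in[n]$ let $m_i(x):=\langle t,\alpha_i^\vee\rangle$. This is $t_i-t_{i+1}$ if $i<n$ and $t_n$ if $i=n$. We define a set of states $\Up_i(x)$, which is empty unless specified, and we declare certain indices \emph{stable}.
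\begin{enumerate}
\item[(S1)] If $i$ and $i+1$ have the same mark, then $i$ is stable.
\item[(S2)] If they have opposite signs, then $\Up_i(x)$ has one element. It has these signs replaced by the arc $(i,i+1)$, and has weight $s_it$.
\item[(S3)] Suppose $(i,i+1)$ is an arc. Let $k=1$ if $i<n$ and $k=2$ if $i=n$. If $\{\frac{\eps-t_i}k\}+\{\frac{-\eps-t_i}k\}>1$, then $\Up_i(x)$ consists of the same diagram with weight $s_it$.
\item[(S4)] If $i<n$ and $(i,\overline{i+1})$ is an arc, replace it and its mirror by two long arcs. Then $\Up_i(x)$ consists of this diagram with the two weights $t$ and $t+\alpha_i$.
\item[(S5)] Suppose $i<n$ and both $i$ and $i+1$ begin long arcs. If $m_i(x)\in2\ZZ$, then $i$ is stable. If $m_i(x)\in(0,1)+2\ZZ$, then $\Up_i(x)$ consists of the same diagram with weight $s_it-\alpha_i$.
\item[(S6)] In all other cases, let $s_ix$ be the result of permuting the positions and the weight by $s_i$. If $\sigma(i)<\sigma(i+1)$, then $i$ is an \emph{ascent} and $\Up_i(x)=\{s_ix\}$. Otherwise $i$ is a \emph{descent}, and it is stable if $m_i(x)\in\ZZ$.
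\end{enumerate}
Let $\Step_i(x)$ be $\Up_i(x)$, together with $x$ itself if $m_i(x)\in\ZZ$ and $i$ is not stable.

\medskip\noindent\textbf{Jumps.}
Let $\alpha$ be the root of an arc of $x$. Call $(x,\alpha)$ \emph{exposed} if no arc encloses this one, no $\circ$ precedes it in case it is long, and the genericity condition holds after omitting its label.

\begin{lemma}\label{comb-lem}
If $(x,\alpha)$ is exposed and $i$ is a descent, then $(s_ix,s_i\alpha)$ is exposed. If $x$ has no descents, then positions $1,\dots,n$ contain marks $\bullet$, followed by signs and short arcs $(p,p+1)$, followed by left endpoints of long arcs.
\end{lemma}

\begin{proof}
A swap creates a nesting only by exchanging adjacent left endpoints, or adjacent right endpoints, of two crossing arcs. This is an ascent, and so is moving a $\circ$ to the left.

Suppose there are no descents. Then $\sigma$ can decrease from one position to the next only in cases (S3), (S5), and their mirrors, where it drops by exactly $1$. Hence the marks $\bullet$ come first and the marks $\circ$ come last. Along an arc $(p,p')$ the value of $\sigma$ drops by $p'-p$, so it drops at every step. Thus $p'=p+1$, or the arc is long and covers only long arcs.
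\end{proof}

For exposed $(x,\alpha)$ we define a multiset $\Jump(x,\alpha)$, again empty unless specified. The recursion ends because descents remove inversions of $\sigma$.
\begin{enumerate}
\item[(J1)] Suppose $x$ has a descent, and let $i$ be the smallest one. Take the multiset union of $\Step_i(y)$ over $y\in\Jump(s_ix,s_i\alpha)$, and add $s_ix$ if $m_i(x)\in\ZZ$.
\item[(J2)] Suppose there are no descents and the arc is $(p,p+1)$ with $p<n$. If $t_p\in\pm\eps+\ZZ$, there is one element, in which the arc is replaced by $\pm$ at $p$ and $\mp$ at $p+1$.
\item[(J3)] Suppose there are no descents and the arc is $(h,\bar h)$. For $h\le p\le n$ put $u_p:=t_p+n-p$ and $u_{\bar p}:=-u_p$. Say that $p$ \emph{passes} $p'$ if
\[ u_p-u_{p'}\in(1,2)+2\ZZ\quad(p'\ne\bar p),\qquad \{\tfrac{\eps-u_p}2\}+\{\tfrac{-\eps-u_p}2\}>1\quad(p'=\bar p). \]
There is one element in each of the following mutually exclusive cases.
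\begin{enumerate}
\item[(a)] Some $p$ with $h<p<\bar h$ has $u_h+u_p\in1+2\ZZ$ and passes all $p'$ with $p<p'<\bar h$. Replace the long arcs at $h$ and $p$ by $(h,p)$ and its mirror, labeled $t_h$.
\item[(b)] We have $u_h\in\pm\eps+2\ZZ$, and $h$ passes all $p'$ with $h<p'\le n$. Replace the arc by the mark $\pm$ at $h$.
\item[(c)] We have $t_h\in-c+2\ZZ$, and $h$ passes all $p'$ with $h<p'\le\bar h$. Replace the arc by the mark $\bullet$ at $h$.
\end{enumerate}
In each case, add to the label of every surviving long arc the number of its endpoints among the listed positions $p'$.
\end{enumerate}

\medskip\noindent\textbf{Moves.}
Exactly one of the following applies to a nonempty state $x$. In the weight of a move, we discard the infinitesimal part of the exponent.
\begin{enumerate}
\item[(M1)] Position $1$ begins an arc with root $\alpha$, and $x=x(r)$ with $0<r<1$. Either move to $x(0)$ with weight $z^{r\alpha}$, or choose $0<r'<r$ and $y\in\Jump(x(r'),\alpha)$ and move to $y^*$ with weight $z^{(r-r')\alpha}$.
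\item[(M2)] Position $1$ has mark $\circ$, or it begins an arc labeled $c$ that covers a $\bullet$. Form a state $w$ with the same weight, represented so that $t_1=c$, as follows. In the first case join $1$ to $\bar1$. In the second case reattach the arc to the last $\bullet$ that it covers, and mark its former right endpoint $\bullet$ if it was short. Let $\alpha$ be the root of the new arc. Either move to $w=w(0)$ with weight $z^\alpha-1$, or choose $0<r'<1$ and $y\in\Jump(w(r'),\alpha)$ and move to $y^*$ with weight $z^{(1-r')\alpha}$.
\item[(M3)] Otherwise, record the mark at position $1$, or record $\circ$ if an arc begins there. Move with weight $1$ to the state $x^-$ obtained by deleting $1$ and $\bar1$. If $(1,p)$ was a short arc, then $p$ receives the mark $\bullet$.
\end{enumerate}
After (M3) we renumber the positions, but each keeps its original character in the weights of later moves.

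A \emph{path from $x$} is a sequence of moves from $x^*$ to the empty state, with elements of multisets counted separately. Its weight is the product of the weights of its moves. Its \emph{output} is the pair $(\mu,\nu)$ in which $n+1-j$ is a part of $\mu$ when the $j$th recorded mark is $\circ$ or $-$, and a part of $\nu$ when that mark is $\circ$ or $+$.

\begin{example}\label{main-ex}
Let $n=2$, and indicate arcs by repeated letters. The state $x_{\varnothing,1}$ is $a{\bullet}{\circ}a$, and its perturbation has $r$ just below $1$.

One choice in (M1) is to jump at the label $1-c$ to ${\bullet}aa{\circ}$, with weight $z_1$. The rest of this path is forced. It has weight $z_2$ and output $((1),(1))$.

The other choice has weight $z_1^2$ and is followed by (M2) with $w=aabb$. Moving to $w$ has weight $z_1/z_2-1$ and leads to $((2),(2))$. There are also two jumps of weight $1$, to ${+}{-}{+}{-}$ and ${-}{+}{-}{+}$. Therefore
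\[ N^{\varnothing,1}_{(1)(1)}=-z_1z_2,\qquad N^{\varnothing,1}_{(1)(2)}=N^{\varnothing,1}_{(2)(1)}=z_1^2,\qquad N^{\varnothing,1}_{(2)(2)}=z_1^2(1-z_1/z_2). \]
\end{example}

\section{Orbit classes}\label{class-sect}

From now on, infinitesimals are replaced by sufficiently small rational numbers. Let $Y=Y_n:=X\times X$. A diagram determines a \emph{base point} $o=(L,L')\in Y$. Here $L'$ is spanned by the $v_p$ at right endpoints and at marks $\bullet$ and $-$. To get $L$, take the analogous span with $+$ in place of $-$, and apply a nontrivial element of the root subgroup of each arc.

These points represent the $B$-orbits on $Y$. Indeed, the locus where $\dim L\cap L'=n-d$ is a homogeneous bundle over an isotropic Grassmannian with fiber $Sp_{2d}/GL_d$. The marks $\bullet$ record the Schubert cell of $L\cap L'$. The arcs and signs form one of the clans that index Borel orbits on the fiber; see \cite{MO} and \cite[\S4.2.2]{Wyser}.

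Write $\Omega_x$ for the orbit of a state $x$. The weak order on clans, together with the Bruhat decomposition of the base, gives the following. The map $P_i\times^B\Omega_x\to P_i\Omega_x$ is birational for ascents and in case (S2), and has degree two in case (S4). In these cases the dense orbit of the image has the diagram described in $\Up_i(x)$. In all other cases $\Omega_x$ is dense in $P_i\Omega_x$.

\begin{lemma}\label{unit-lem}
Let $\Omega_x\subseteq C_\mu\times C_\nu$. For each arc with root $\alpha$ there is a $B$-semi-invariant unit $f_\alpha$ on $\Omega_x$ with character $z^\alpha$. The product of these units over all arcs weakly under a given arc extends to a regular function on $C_\mu\times C_\nu$. The stabilizer $B_o$ is the semidirect product of a unipotent group and $T_o=\bigcap_\alpha\ker\alpha$.
\end{lemma}

\begin{proof}
Fix an arc $(p,p')$, and let $L_Q$ and $L'_Q$ be the subspaces induced in $Q=F_{p'}/F_{p-1}$. Their echelon bases vary regularly on $C_\mu\times C_\nu$. Consider the matrix of $L_Q\oplus L'_Q\to Q$. The pivots of $L_Q+L'_Q$ and of $L_Q\cap L'_Q$ are constant on $\Omega_x$. Keep the rows at the former pivots, and delete the columns of $L'_Q$ at the latter.

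The resulting minor does not vanish on $\Omega_x$, so it is semi-invariant there. Evaluating the pivots at $o$ shows that its character is $\prod z^\gamma$, taken over the roots $\gamma$ of the arcs in $[p,p']$. These minors determine the $f_\alpha$ by a unitriangular change of variables. Finally, the image of $B_o$ in $T$ lies in the kernel of each $\alpha$, and this common kernel fixes $o$.
\end{proof}

Put $a=(\eps-c)/2$ and $b=-(\eps+c)/2$. Both numbers are small and negative. Let $\cL$ be the $\QQ$-line bundle $\cO(a)\boxtimes\cO(b)$, where $\cO(1)=\det L^*$, and let $\mathsf p_\mu$ be the Pl\"ucker coordinate indexed by $J(\mu)$. Write the labels of $x$ as $c+r_\alpha$ for short arcs and $c+2r_\alpha$ for long arcs. Then
\[ \theta_x:=(\mathsf p_\mu^{\,a}\boxtimes\mathsf p_\nu^{\,b})\prod_\alpha f_\alpha^{r_\alpha} \]
is a nowhere vanishing fractional section of $\cL$ on $\Omega_x$, with character $z^t$. In fact, $t$ is the weight of a state on a given orbit exactly when $z^t$ agrees with the fiber $\cL_o$ on the identity component $T_o^\circ$.

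By a \emph{compactification} we mean an equivariant smooth projective compactification with simple normal crossing boundary, on which the given maps extend. Choose one for $\Omega_x$, with map $\varphi$ to $Y$, and define
\[ \cF(x):=z^t\,\varphi_*[\cO(\lfloor\dv\theta_x\rfloor)]\in z^tK_T(Y),\qquad \cl x:=(-1)^{\dim\Omega_x}\cF(x). \]
Multiplying $\theta_x$ by $f_\alpha$ does not change this class.

We need a slightly more general version. A \emph{datum} of weight $t$ is a smooth quasi-projective $T$-variety $U$, with an equivariant map $\varphi:U\to Y$, an equivariant line bundle $\cN$, and an equivariant isomorphism $z^{kt}\cN^k\to\varphi^*\cL^k$ for some $k>0$. On a compactification, let $\bar\cN$ be the extension for which this map vanishes to an order in $[0,k)$ along each boundary component. The \emph{class} of the datum is $z^t\varphi_*[\bar\cN]$.

By Lemma~\ref{klt-lem}, the class does not depend on the compactification and is unchanged on shrinking $U$. It can also be computed on an equivariant Galois cover by taking invariants. The next lemma is an equivariant counterpart of a principle of Koll\'ar \cite{Kollar}.

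\begin{lemma}\label{fiber-lem}
Consider a $B$-equivariant datum of weight $t$ on a connected variety $U$. Let $\Omega$ be the dense orbit in $\varphi(U)$, and let $Z$ be the fiber over its base point $o$. Write $\chi(\bar Z,\bar\cN)=\sum_jn_jz^{\gamma_j}|_{T_o}$, with distinct characters and $n_j\ne0$. Then each $(\Omega,t+\gamma_j)$ is a state, and the class of the datum is $\sum_jn_j\cF(\Omega,t+\gamma_j)$.
\end{lemma}

\begin{proof}
After passing to a finite cover of $T_o^\circ$, twist $\cN|_Z$ by $z^t\cL_o^{-1}$. Its $k$th power is then equivariantly trivial, which defines an equivariant cyclic cover $Z'\to Z$. By Lemma~\ref{klt-lem}, the twisted cohomology of $\bar\cN$ is a summand of $H^*(\bar Z',\cO)$. A connected group acts trivially on the latter, by Hodge theory. Thus $z^{t+\gamma_j}$ agrees with $\cL_o$ on $T_o^\circ$, which is the first claim.

Shrink $U$ to $B\times^{B_o}Z$. Write $T=T'\times T_o^\circ$ and let $\Gamma=T'\cap T_o$. Choose a $T_o$-stable subvariety $A$ of the unipotent radical of $B$ that maps isomorphically onto the orbit of $o$ under that radical. Then $T'A\to\Omega$ is a Galois cover with group $\Gamma$, and $U$ pulls back to $T'A\times Z$. The group $T\times\Gamma$ acts on $Z$ through its projection to $T_o^\circ\times\Gamma=T_o$.

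Translation by $T'A$ identifies the pullback of $\cN$ with $\cO\boxtimes\cN|_Z$. It also writes the isomorphism in the datum as an exterior product, whose first factor depends only on $\Omega$ and $t$. Using a product compactification, we find that the class is the $\Gamma$-invariant part of $C\cdot\chi(\bar Z,\bar\cN)$, where $C$ depends only on $\Omega$ and $t$. This expression is additive in the fiber character. For the datum $z^{\gamma_j}\cO$ on $\Omega$ itself, it equals $\cF(\Omega,t+\gamma_j)$.
\end{proof}

We record two divisors. First suppose all positions lie on long arcs, so that $\Omega_x$ is open. Let $D_j$ be the divisor where the subspaces induced in $F_j^\perp/F_j$ are not transverse. Let $H_+$ and $H_-$ be the divisors where $L$ and $L'$, respectively, meet $F_n$. Off $H_\pm$, both subspaces are graphs of symmetric matrices. The $f_\alpha$ are ratios of consecutive principal minors of the difference, and each nonempty minor has simple poles along $H_\pm$. Hence
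\begin{equation}\label{long-eq}
\dv\theta_x=\frac{t_1-c}2D_0+\sum_{j=1}^{n-1}\frac{t_{j+1}-t_j}2D_j+\frac{\eps-t_n}2H_++\frac{-\eps-t_n}2H_-.
\end{equation}
The dense orbits of $D_0$, $D_j$, and $H_\pm$ have, respectively, the mark $\circ$ at $1$, the arc $(j,\overline{j+1})$, and the mark $\pm$ at $n$. Apart from mirrors, their other positions lie on long arcs.

Second, a short arc $(p,p+1)$ corresponds to the open orbit in $\PP^1\times\PP^1$, where $\PP^1$ parametrizes lines in $\langle v_p,v_{p+1}\rangle$. The bundle $\cO(1)$ has degree two on this $\PP^1$. If $D$ is the diagonal and $H_\pm$ are the two Borel-stable rulings, then the divisor is
\begin{equation}\label{short-eq}
(t_p-c)D+(\eps-t_p)H_++(-\eps-t_p)H_-.
\end{equation}

\begin{lemma}\label{step-lem}
Let $m=m_i(x)$. If $i$ is stable then $R_i^m\cl x=\cl x$. Otherwise $-R_i^m\cl x=\sum_{y\in\Up_i(x)}\cl y$. Consequently, if $\iota=1$ when $m\in\ZZ$ and $\iota=0$ otherwise, then
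\[ (\iota-R_i^m)\cl x=\sum_{y\in\Step_i(x)}\cl y. \]
\end{lemma}

\begin{proof}
Let $E$ be a $B$-equivariant compactification of $\Omega_x$, and consider $P_i\times^BE\to\PP^1$. Translate $\theta_x$ by $s_i$ and then by the root subgroup of $\alpha_i$. This gives a semi-invariant fractional section with character $z^{s_it}$. By the Bruhat decomposition of $SL_2$, its divisor is $P_i\times^B\dv\theta_x$ plus $m$ times the fiber over the $B$-fixed point. Localization at the two $T$-fixed fibers shows that the class of this datum is
\[ z^{s_it}\left(\frac{s_i(g)}{1-z^{\alpha_i}}+\frac{z^{\lfloor m\rfloor\alpha_i}g}{1-z^{-\alpha_i}}\right)=R_i^m\cF(x),\qquad g=z^{-t}\cF(x). \]
We evaluate this class using Lemma~\ref{fiber-lem}.

For ascents and in (S2), the fiber is a point. In (S4), it consists of two points exchanged by $T_o$, and has character $1+z^{\alpha_i}$. In (S1), it is $\PP^1$ with the trivial bundle.

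In (S3) and (S5), the fiber is the $\PP^1$ of points $[g,g^{-1}o]$ with $g\in SL_2$. The points $g^{-1}o$ differ from $o$ only in positions $i$, $i+1$, and their mirrors, so \eqref{long-eq} and \eqref{short-eq} apply in these positions. In (S3), the divisor on the fiber has degree zero and coefficients $m$ and $(\pm\eps-t_i)/k$. Its floor has degree $-2$ when the stated inequality holds, and degree $-1$ otherwise. The group $T_o$ acts trivially.

In (S5), the coefficients are $m$ at the point $g=1$ and $-m/2$ at two other points. Choose labels with $-2<m\le0$. The Euler characteristic is then $1$ if $m=0$, is $0$ if $-1\le m<0$, and is $-z^{-\alpha_i}$ if $m<-1$.

Descents follow from ascents, since \eqref{R-eq} gives $\pi_i^2=\pi_i$ and $R_i^{m}R_i^{-m}=0$ for $m\notin\ZZ$.
\end{proof}

\begin{lemma}\label{pert-lem}
If $x$ and $x^*$ have weights $t$ and $t^*$, then $z^{-t}\cF(x)=z^{-t^*}\cF(x^*)$.
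\end{lemma}

\begin{proof}
We have $\theta_{x^*}/\theta_x=(\mathsf p_\mu\boxtimes\mathsf p_\nu)^{\delta/2}\prod f_\alpha^{\delta_\alpha}$. Here $0<\delta_\alpha\ll\delta$, and $\delta_\alpha$ is much larger for an arc than for any arc enclosing it. Hence $\prod f_\alpha^{\delta_\alpha}$ is a product of small positive powers of the regular functions in Lemma~\ref{unit-lem}. Their poles lie over the boundary of $C_\mu\times C_\nu$, where $\mathsf p_\mu\boxtimes\mathsf p_\nu$ vanishes. So the divisor of the ratio is effective and arbitrarily small, and adding it does not change the floor.
\end{proof}

Let $P\supseteq B$ be a parabolic subgroup and let $\Lambda\subseteq Y$ be a $P\times P$-orbit. Taking associated graded subspaces for the flag fixed by $P$ gives an affine bundle $\rho:\Lambda\to Y_\Lambda$ over a projective homogeneous variety. We define $\cL$ and classes on $Y_\Lambda$ as above, using the determinants of the graded subspaces. Then $\rho^*\cL=\cL|_\Lambda$.

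\begin{lemma}\label{levi-lem}
There is a $K_T(\mathrm{pt})$-linear map $\Phi:K_T(Y_\Lambda)\to K_T(Y)$ with the following property when $c$ is small. It takes the class of an orbit $\Omega$ with section $\theta$ to the class of $\rho^{-1}(\Omega)$ with section $\rho^*\theta$. It also takes the boundary ideal class of a product of Schubert cells to that of its preimage.
\end{lemma}

\begin{proof}
Take a $P\times P$-equivariant compactification of $\Lambda$, with boundary $\partial$ and maps $\varphi$ to $Y$ and $\bar\rho$ to $Y_\Lambda$. By homogeneity, it and its boundary are locally trivial over $Y_\Lambda$. Set $\Phi(g)=\varphi_*(\cO(-\partial)\otimes\bar\rho^*g)$.

The identification of $\det L$ with the determinant of its associated graded is a projection of the Pl\"ucker vector. It therefore extends regularly to the boundary, and vanishes exactly where $L$ leaves its $P$-orbit. The same holds for $L'$. After base change to a compactification of $\Omega$, we get $\dv\rho^*\theta=\bar\rho^*\dv\theta+aE+bE'$, where $E$ and $E'$ are fixed effective divisors whose supports cover $\partial$. As $a$ and $b$ are small and negative, the floor is $\bar\rho^*\lfloor\dv\theta\rfloor-\partial$. This proves the first property.

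For $\theta=\mathsf p_\mu^{\,a}\boxtimes\mathsf p_\nu^{\,b}$, the floor on a product of Bott--Samelson resolutions is minus the boundary. So the second property is a special case of the first.
\end{proof}

\section{Expansions}\label{exp-sect}

This section shows that each move is an identity among the classes $\cl x$, and then proves Theorem~\ref{main-thm}. For an arc with root $\alpha$, the class $z^{-r\alpha}\cl{x(r)}$ is a step function of $r$. We write $\cl{x(r^\pm)}$ for the one-sided limits of $\cl{x(r)}$.

Let $P$ be the stabilizer of $F_1$. There are four orbits $\Lambda$, one for each mark that (M3) can record, and each has $Y_\Lambda=Y_{n-1}$. The map $\rho$ sends $\Omega_x$ onto $\Omega_{x^-}$, where we form the diagram of $x^-$ as in (M3) for any $x$.

\begin{lemma}\label{chain-lem}
\begin{enumerate}
\item[(a)] In (M3), the orbit $\Omega_x$ is dense in $\rho^{-1}(\Omega_{x^-})$, and $\cF(x)=z^{t_1e_1}\Phi\,\cF(x^-)$, where $t_1\in\{\pm c,\pm\eps\}$.
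\item[(b)] Suppose position $1$ of $w$ begins an arc with root $\alpha$. Then $f_\alpha$ extends regularly to the closure of $\Omega_w$ in $\rho^{-1}(\Omega_{w^-})$, and $\cl{w(r^-)}=\cl{w(r)}$ for $r\notin\ZZ$.
\item[(c)] In (M2), we have $\cl x=\cl{w(1^-)}-\cl{w(0)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the marks $\bullet$ and $\pm$, the preimage in (a) is a single orbit. In the fourth case neither $L$ nor $L'$ contains $v_1$. Let $p_1<\dots<p_k$ be the positions of the marks $\bullet$ in $x^-$. The orbits in the preimage have, in order,
\begin{equation}\label{chain-eq}
\text{the arc }(1,p_1),\ \dots,\ \text{the arc }(1,p_k),\quad\text{the arc }(1,\bar1),\quad\text{the mark $\circ$ at }1.
\end{equation}
Choose $v\in L$ and $v'\in L'$ with $v_{\bar1}$-coefficient $1$. Let $K$ be the intersection of the two subspaces induced in $F_1^\perp/F_1$. The functional $\omega(v-v',\cdot)$ on $K$ is independent of these choices. The $j$th orbit is the locus where its first nonzero value on the echelon basis of $K$ is the $j$th. If the functional vanishes, we can arrange that $v-v'$ is a multiple of $v_1$. The last two orbits are distinguished by whether this multiple is zero.

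Thus the closures of the orbits \eqref{chain-eq} in the preimage form a chain of affine subbundles. Each is cut out in its predecessor by the corresponding function $f_\alpha$. When $t_1=c$, the section on any of these orbits is the restriction of $\rho^*\theta_{x^-}$. Part (a) now follows from Lemma~\ref{levi-lem}, and we also have the first claim in (b).

Let $U$ be the closure of $\Omega_w$ in the preimage. Let the root subgroup $\mathbb G_a$ of $\alpha$ act on $L$ alone. It preserves $U$ and $\theta_{w(0)}$, and it translates $f_\alpha$. Choose a $T\ltimes\mathbb G_a$-equivariant compactification of $U$ on which $f_\alpha$ is a morphism to $\PP^1$. Over $\CC$ this morphism is a product. Hence $f_\alpha^{-1}(0)$ is smooth, reduced, and transverse to the boundary, and it compactifies the next orbit in \eqref{chain-eq}. Now
\[ \dv\theta_{w(r)}=\dv\theta_{w(0)}+r\bigl(f_\alpha^{-1}(0)-f_\alpha^{-1}(\infty)\bigr). \]
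Decreasing $r$ slightly changes the floor only when $r\in\ZZ$, and then it removes $f_\alpha^{-1}(0)$. This proves (b), and it gives $\cF(w(0))-\cF(w(0^-))=\cF(x)$. Part (c) follows by periodicity.
\end{proof}

It remains to compute the right limits. The \emph{polar set} of $(x,\alpha)$ is the set of limits in $Y$ of sequences in $\Omega_x$ along which $f_\alpha\to\infty$.

\begin{theorem}\label{jump-thm}
Let $(x,\alpha)$ be exposed. Then $\cl{x(0^+)}=\cl{x(0)}$, and for $0<r<1$,
\[ \cl{x(r^+)}-\cl{x(r)}=\sum_{y\in\Jump(x(r),\alpha)}\cl y. \]
For each such $y$, the orbit $\Omega_y$ lies in the polar set, and the weight of $y$ is congruent to that of $x(r)$ modulo the root lattice.
\end{theorem}

We treat the open orbit first.

\begin{lemma}\label{long-lem}
Theorem~\ref{jump-thm} holds when all positions lie on long arcs.
\end{lemma}

\begin{proof}
Here $\alpha=2e_1$. Fix $0\le r<1$ and let $t$ be the weight of $x(r)$.

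We first show that only one orbit can contribute. On a $B$-equivariant compactification, a small change in $t$ removes from the floor a reduced union of boundary components with integer coefficients. By inclusion-exclusion, the change in the class is an alternating sum of classes of data of weight $t$, supported on intersections of these components. By Lemma~\ref{fiber-lem}, it is an integer combination of classes $\cl y$, where $\Omega_y$ is not open and the weight of $y$ lies in $t+\ZZ^n$. When $r$ increases, the components involved are poles of $f_\alpha$, so these orbits lie in the polar set.

Since $t_2,\dots,t_n$ are generic, no such $y$ has a mark in $[2,\bar2]$ or a short arc within $[2,\bar2]$. So $y$ has a mark at $1$ or a short arc $(1,p)$, and apart from the mirror of this, all of its positions lie on long arcs. These diagrams require different values of $t_1$ modulo $\ZZ$. Hence at most one orbit $\Omega$ occurs. If there is none, both sides of the desired identity vanish.

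Next, the classes of the states on $\Omega$ with weights in $t+\ZZ^n$ are linearly independent over $\ZZ$. After dividing by $z^t$, their restrictions to the base point $o$ are distinct characters of $T_o$ times the $K$-theoretic Euler class of the normal space. The fixed component of $T_o^\circ$ through $o$ is $Y_{n-1}$ or $\PP^1\times\PP^1\times Y_{n-2}$, and $\Omega$ contains a neighborhood of $o$ in this component. Thus every normal weight is nontrivial on $T_o^\circ$, and the Euler class is not a zero divisor.

If $\Omega$ has the mark $\circ$ at $1$, then it is dense in $D_0$. The coefficient of $D_0$ in \eqref{long-eq} is $r$, whose floor is right continuous. Restricting to $o$ shows that the difference is zero. This includes the case $r=0$.

In the other cases $r>0$, so by Lemma~\ref{chain-lem}(b) we may compute $\Delta:=\cl{x(r^+)}-\cl{x(r^-)}$. We transport $\Omega$ to a divisor by a sequence of ascents:
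\begin{enumerate}
\item[(a)] move the endpoint $p$ of the arc $(1,p)$ right to $\bar2$, reaching $D_1$;
\item[(b)] move the mark $\pm$ from $1$ to $n$, reaching $H_\pm$;
\item[(c)] move the mark $\bullet$ from $1$ to $\bar1$, reaching $D_0$.
\end{enumerate}
At the same time, apply the same reflections to the vector $u$ of (J3), for all parameters near $r$. This gives a sequence of families of states on the open orbit. The preceding arguments apply to each family, with the positions permuted. So the two-sided difference for each family is uniquely a combination of classes on the corresponding transported orbit.

Consider one step $s_i$, from a family $x'$ to a family $x''$, with differences $\Delta'$ and $\Delta''$. By genericity $m_i\notin\ZZ$, and if $i=n$ then $u_n\notin\pm\eps+\ZZ$. The changes of weight in (S3) and (S5) are exactly $u\mapsto s_iu$. Their conditions hold for exactly one of $x'$ and $x''$. They hold for $x'$ precisely when the moving position passes the next one in the sense of (J3).

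If it does not pass, then $\Delta'=-R_i\Delta''$ by Lemma~\ref{step-lem}, with the appropriate superscript on $R_i$. Every state in $\Delta''$ has a non-stable descent at $i$, so $\Delta'=0$. If it passes, then $\Delta''=-R_i\Delta'$, and this operator replaces each $\cl y$ in $\Delta'$ by $\cl{s_iy}$. By linear independence, $\Delta''$ then determines $\Delta'$.

For the last family, the coefficient of the divisor in \eqref{long-eq} decreases with $r$. Modulo $\ZZ$, it equals
\[ \text{(a) }\ \frac{1-u_1-u_p}2,\qquad\text{(b) }\ \frac{\pm\eps-u_1}2,\qquad\text{(c) }\ \frac{-t_1-c}2. \]
No other boundary divisor contains the base point. Restricting to that point shows that the last difference is zero unless the coefficient is an integer. In that case it is the signed class of the divisor's dense orbit with the transported weight.

Finally, undo the ascents. Each step of type (S5) changed the label of the passed arc by $1$ modulo $2$, and each step acted on $t$ as $s_i$ modulo the root lattice. We obtain the state in (J3), with the required congruence.
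\end{proof}

\begin{proof}[Proof of Theorem~\ref{jump-thm}]
First suppose $x$ has no descents. By Lemmas~\ref{comb-lem} and \ref{chain-lem}(a), the orbit $\Omega_x$ is dense in an orbit $\Lambda$ for which $Y_\Lambda$ is the product of some $Y_k$ and one copy of $\PP^1\times\PP^1$ for each mirror pair of short arcs. Likewise, the diagrams in (J2) and (J3) are dense in the preimages of the corresponding orbits of $Y_\Lambda$. By Lemma~\ref{levi-lem}, it suffices to treat the factor containing our arc. For $Y_k$ this is Lemma~\ref{long-lem}.

For $\PP^1\times\PP^1$, blow up the common point of the three curves in \eqref{short-eq}. The floor of the coefficient of $D$ is right continuous. The poles $H_\pm$ contribute the states in (J2). The exceptional curve has coefficient $-t_p-c$. When this is an integer, the floor restricts to that curve with degree $-\{-2c\}-\{c+\eps\}-\{c-\eps\}=-1$, so it contributes nothing.

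Now let $i$ be the smallest descent. Put $x'=s_ix$ and $m(r)=m_i(x'(r))$, so that $\cl{x(r)}=-R_i^{m(r)}\cl{x'(r)}$. There are three possibilities, according to the endpoints in $x$ of the arcs with root $\alpha$.
\begin{itemize}
\item Neither $i$ nor $i+1$ is such an endpoint. Then $m$ is a non-integer constant, by genericity.
\item Position $i+1$ is a left endpoint, or $i$ is a right endpoint. As $i$ is a descent and the arc is exposed, the arc is short and the other position has mark $\circ$ or $\bullet$, respectively. Then $m(r)\equiv r$ modulo $\ZZ$.
\item Position $i$ is a left endpoint, or $i+1$ is a right endpoint. Then $m$ is decreasing. Also $m(0)\notin\ZZ$, since otherwise we would have $\circ$ at $i+1$ or $\bullet$ at $i$, and $i$ would not be a descent.
\end{itemize}
In all cases the operator is right continuous at $r=0$, so $\cl{x(0^+)}=\cl{x(0)}$ by induction. For $0<r<1$, the value $m(r)$ can be an integer only in the third case. With $\iota$ as in Lemma~\ref{step-lem}, we get
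\[ \cl{x(r^+)}-\cl{x(r)}=\iota\cl{x'(r)}+\bigl(\iota-R_i^{m(r)}\bigr)\bigl(\cl{x'(r^+)}-\cl{x'(r)}\bigr). \]
By induction, every $y\in\Jump(x'(r),s_i\alpha)$ has $m_i(y)\equiv m(r)$ modulo $\ZZ$. Lemma~\ref{step-lem} therefore turns this identity into (J1). The congruence of weights persists, because every element of $\Step_i(y)$ has weight congruent to $s_i$ applied to the weight of $y$.

Finally, consider $f_\alpha$ on the variety $P_i\times^BE$ used in Lemma~\ref{step-lem}, where $E$ compactifies $\Omega_{x'}$. Its poles include the $P_i$-translates of the poles of $f_{s_i\alpha}$. In the third case they also include the fiber over the $B$-fixed point. The images of these poles contain all the orbits produced by (J1).
\end{proof}

\begin{theorem}\label{exp-thm}
Let $x$ be a state with infinitesimal weight $t$. There are finitely many paths from $x$, their weights have the form stated in Theorem~\ref{main-thm}, and
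\[ z^{-t}\cl x=\sum_{\mu,\nu}\ \sum_{\Pi\in\Path(x;\mu,\nu)}(-1)^{|\mu|+|\nu|}\wt(\Pi)\,\cI_\mu\boxtimes\cI_\nu. \]
\end{theorem}

\begin{proof}
Along a path, all labels are generic except possibly the one at position $1$. So the pairs in (M1) and (M2) are exposed, and each state has finitely many moves.

A move of type (M1) or (M2) that is not a jump either sets $r=0$ or moves backward in the list \eqref{chain-eq}. A jump lands in the polar set, which is disjoint from $\rho^{-1}(\Omega_{x^-})$ by Lemma~\ref{chain-lem}(b). After a jump, either position $1$ has mark $\bullet$ or $\pm$, so that (M3) follows, or $\dim\Omega_{x^-}$ has dropped. Hence paths have bounded length, and we may replace all infinitesimals by small rational numbers.

Summing the discontinuities of the step function, Theorem~\ref{jump-thm} and Lemma~\ref{chain-lem}(b) give
\[ \cl{x(r^-)}=z^{r\alpha}\cl{x(0)}+\sum_{0<r'<r}z^{(r-r')\alpha}\sum_{y\in\Jump(x(r'),\alpha)}\cl y\qquad(0<r\le1). \]
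For $r<1$ the left side is $\cl{x(r)}$, and this is (M1). Applying the identity to $w$ with $r=1$ and using Lemma~\ref{chain-lem}(c) gives (M2). Lemma~\ref{pert-lem} accounts for the perturbations, and Lemmas~\ref{levi-lem} and \ref{chain-lem}(a) account for (M3). Induction now gives the formula, except that each path has an exact monomial $z^\gamma$ whose exponent may differ infinitesimally from the one prescribed.

At every move, the old weight is congruent modulo the root lattice to the new weight plus the exact exponent collected. Since we divided by $z^t$, the total $\gamma$ lies in the root lattice. It therefore has no infinitesimal part. It is also a nonnegative combination of positive roots, and hence a nonnegative integer combination of simple roots.
\end{proof}

The last ingredient identifies the quantum structure constants with the class of a single state. The divisor in its proof is a counterpart of the variety $\Gamma_{d-1,1}$ in \cite{BCMP3}. We regard $Y_d$ as the set of pairs in $Y$ that contain $F_{n-d}$, with its divisor $D_0$.

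\begin{lemma}\label{start-lem}
Let $\xi_{\lambda,d}:=\sum_{\mu,\nu}N^{\lambda,d}_{\mu\nu}\,\cI_\mu\boxtimes\cI_\nu$. If $d\le n-\ell(\lambda)$ then $\xi_{\lambda,d}=z^{-t}\cF(x_{\lambda,d})$, where $t=-c\sum_{p\in J(\lambda)}e_p$. Otherwise $\xi_{\lambda,d}=0$.
\end{lemma}

\begin{proof}
For $d>n$, the two terms in Theorem~\ref{qc-thm} cancel because $\chi\circ\psi=\chi$. Suppose $0<d\le n$, and let $D\subset W_d$ be the divisor where $L\cap L'\ne K$. It is locally a generic symmetric determinantal hypersurface times a smooth variety, so it has rational singularities.

The second term in Theorem~\ref{qc-thm} is an Euler characteristic on a smooth variety. This variety consists of a point $(K',L,L',L''')\in W_{d-1}$, a hyperplane $K_1\subset L'''$, and a Lagrangian $L''\supset K_1$. It is birational to $D$ over $X^3$, through the formulas
\[ K=K'\cap L'',\qquad K'=L\cap L',\qquad K_1=L''\cap K'^\perp,\qquad L'''=K_1+K'. \]
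Hence $\xi_{\lambda,d}$ is the pushforward to $Y$ of $\cO_{W_d}(-D)\cdot\cI_\lambda$, where $\cI_\lambda$ is pulled back along $L''$. This also holds for $d=0$, with $D=\varnothing$. The correspondence is $G$-equivariant, so it commutes with each $\pi_i$.

For $\lambda=\varnothing$ we have $L''=F_n$, and $K$ ranges over a Grassmannian of subspaces of $F_n$. Thus $\xi_{\varnothing,d}$ is obtained from $[\cO_{Y_d}(-D_0)]$ by the operators $\pi_i$ in a reduced word that moves the first $n-d$ positions past the next $d$.

Let $x_0$ be the state with $n-d$ initial marks $\bullet$, followed by $d$ long arcs labeled $-c$, and let $t_0$ be its weight. By \eqref{long-eq}, its divisor on $Y_d$ has floor $-D_0$. The fractional part has coefficient less than $1$ on $D_0$ and small coefficients on $H_\pm$. Since $D_0$ has rational singularities, $(Y_d,D_0)$ is purely log terminal by inversion of adjunction \cite[Thm.~5.50]{KM}. So the fractional part is klt, and Lemma~\ref{klt-lem} gives
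\begin{equation}\label{start-eq}
z^{-t_0}\cF(x_0)=[\cO_{Y_d}(-D_0)].
\end{equation}
The reduced word above acts on $x_0$ by ascents with $m_i=0$, and ends at $x_{\varnothing,d}$. This proves the lemma for $\lambda=\varnothing$.

Now suppose $J(\lambda^+)=s_iJ(\lambda)$ and $|\lambda^+|=|\lambda|+1$, so that $\xi_{\lambda^+,d}=(\pi_i-1)\xi_{\lambda,d}$. We may assume $d\le n-\ell(\lambda)$. Then $m=m_i(x_{\lambda,d})$ is $-c$ or $-2c$, so $R_i^mz^t=z^{s_it}(\pi_i-1)$. If $d\le n-\ell(\lambda^+)$, then $i$ is an ascent and $s_ix_{\lambda,d}=x_{\lambda^+,d}$. Otherwise $i=n$, and $(n,\bar n)$ is an arc labeled $-c$, for which the inequality in (S3) fails. In both cases Lemma~\ref{step-lem} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
The orbit of $x_0$ is dense in $Y_d$, and $x_{\lambda,d}$ is reached from it by $d(n-d)+|\lambda|$ ascents. Its orbit therefore has dimension
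\[ d(d+1)+d(n-d)+|\lambda|=|\lambda|+(n+1)d. \]
Substitute Lemma~\ref{start-lem} into Theorem~\ref{exp-thm}, and compare coefficients of $\cI_\mu\boxtimes\cI_\nu$.
\end{proof}

\section{Affine analogues}\label{aff-sect}

Consider the affine Grassmannian of $PSp_{2n}$, with Schubert varieties taken for the Iwahori subgroup over $B^-$. Its equivariant $K$-homology has a Pontryagin product $\odot$, which after localization adds the coweights indexing the fixed points \cite{LSS}. Its minuscule orbit is $X$, so each $\cO^\mu$ is an affine Schubert class.

Let $J\subset[2n]$ have $J\cap\bar J=\varnothing$ and $|J|=n-d$. The orbit of the coweight $e_1+\dots+e_{n-d}$ is an affine bundle over the isotropic Grassmannian $GV_J$. Let $\cO_J$ be the class of the closure of the preimage of $B^-V_J$, and put $\ell(J):=\dim BV_J$. Let $x_J$ be the state with $\bullet$ on $J$, with $\circ$ on $\bar J$, and with long arcs labeled $-\eps$ elsewhere. Define
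\[ N^J_{\mu\nu}:=(-1)^{\ell(J)-|\mu|-|\nu|}\sum_{\Pi\in\Path(x_J;\mu,\nu)}\wt(\Pi). \]

\begin{theorem}\label{aff-thm}
It holds that $\cO^\mu\odot\cO^\nu=\sum_JN^J_{\mu\nu}\,\cO_J$.
\end{theorem}

\begin{proof}
Choose a shortest word in the $s_i$ that carries $[n-d]$ to $J$. Let $\pi_J$ and $\bar\pi_J$ be the corresponding products of the operators $\pi_i$ and $\pi_i-1$. Equation \eqref{start-eq} holds with the labels $-\eps$ as well, by the same proof. The word then acts by ascents with $-1<m_i<0$. Hence
\[ \xi_J:=\bar\pi_J[\cO_{Y_d}(-D_0)]=z^{-t}\cF(x_J), \]
where $t$ is the weight of $x_J$. Since $\dim Y_d$ is even, Theorem~\ref{exp-thm} gives $N^J_{\mu\nu}=\chi(\xi_J\cdot\cO^\mu\boxtimes\cO^\nu)$.

Let $U_J\subset Y$ be the locus where $L\cap L'\in BV_J$. We claim that
\begin{equation}\label{sum-eq}
\pi_J[\cO_{Y_d}]=\sum_{U_{J'}\subseteq\overline{U_J}}\xi_{J'}.
\end{equation}
Write $[\cO_{Y_d}]=[\cO_{Y_d}(-D_0)]+[\cO_{D_0}]$. The first class is invariant under the stabilizer of $F_{n-d}$. Expanding $\pi_J$ in the operators $\pi_i-1$ therefore turns it into the terms with $|J'|=|J|$. The class $[\cO_{D_0}]$ is obtained from $[\cO_{Y_{d-1}}]$ by Demazure operators, since $D_0$ has rational singularities. So $\pi_J[\cO_{D_0}]=\pi_{J^+}[\cO_{Y_{d-1}}]$, where $\overline{U_{J^+}}$ is the part of $\overline{U_J}$ on which $\dim L\cap L'>n-d$. The claim follows by induction on $d$.

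The $B$-orbits on the stack of symplectic bundles on $\PP^1$ framed at $\infty$ are indexed by the elements $y$ of the coroot lattice. Their closures define the opposite affine Schubert classes $\cB^y$, on which the $\pi_i$ act in the usual way. The pairing of $\cB^y$ with the $K$-homology Schubert class indexed by $y'$ is $1$ if the orbit $y'$ lies in the closure of the orbit $y$, and is $0$ otherwise \cite{LSS,LLMS}.

Define a map $\kappa$ from $Y$ to this stack. Starting from the trivial bundle $\mathcal E_0$, allow simple poles with residues in $L$ at $0$ and in $L'$ at $1$, and twist by $\cO(-\infty)$. If $\dim L\cap L'=n-d$, the result is $\mathcal E\cong\cO(1)^{n-d}\oplus\cO^{2d}\oplus\cO(-1)^{n-d}$, whose positive part has fiber $L\cap L'$. So the nonempty preimages of $B$-orbits are the sets $U_J$.

The map $\kappa$ is smooth. Indeed, let $\mathcal A=\ad\mathcal E+\ad\mathcal E_0$. The sections of $\mathcal A/\ad\mathcal E$ form the tangent space of $Y$, and the differential of $\kappa$ is the connecting map to $H^1(\ad\mathcal E(-\infty))$. Its cokernel is $H^1(\mathcal A(-\infty))$, which is a quotient of $H^1(\ad\mathcal E_0(-\infty))=0$.

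It follows that $\kappa^*\cB^{[n-d]}=[\cO_{Y_d}]$, and hence that $\kappa^*\cB^J=\pi_J[\cO_{Y_d}]$. Since $\kappa$ is open, all other classes $\cB^y$ pull back to zero, and the closure relations among the $U_J$ agree with those on the stack. On fixed points $\kappa$ adds coweights. By localization, the pairing of $\cB^y$ with $\cO^\mu\odot\cO^\nu$ is $\chi(\kappa^*\cB^y\cdot\cO^\mu\boxtimes\cO^\nu)$. By \eqref{sum-eq}, the two sides of the theorem have the same pairing with every $\cB^y$.
\end{proof}

Let $\cO^J\in K_T(G/B)$ be the pullback of the class of $\overline{B^-V_J}$, so that $\cO^{J(\mu)}$ is the pullback of $\cO^\mu$. Let $q_1,\dots,q_n$ be the quantum parameters of the simple coroots.

\begin{corollary}\label{flag-cor}
In $QK_T(Sp_{2n}/B)$ it holds that
\[ \cO^{J(\mu)}\star\cO^{J(\nu)}=\sum_{d=0}^nq_{n-d+1}\,q_{n-d+2}^2\cdots q_n^d\sum_{|J|=n-d}N^J_{\mu\nu}\,\cO^J. \]
\end{corollary}

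\begin{proof}
The $K$-theoretic Peterson theorem, conjectured in \cite{LLMS} and proved in \cite{Kato}, gives a $K_T(\mathrm{pt})$-algebra map $\Psi$ from the $K$-homology of the identity component to a localization of $QK_T(G/B)$. It satisfies $\Psi(\cO_J)=q^{-(e_1+\dots+e_{|J|})}\cO^J$, where the exponent is read in the coroot lattice.

For $d>0$, the bundle $\cO(-D_0)$ has no cohomology along the second factor of $Y_d$. So $\chi(\xi_J\cdot\cO^\mu\boxtimes1)=0$, and Theorem~\ref{aff-thm} gives $\cO^\mu\odot\cO^\varnothing=\cO_{J(\mu)}$. Therefore
\[ \cO_{J(\mu)}\odot\cO_{J(\nu)}=\cO_{J(\varnothing)}\odot\sum_JN^J_{\mu\nu}\,\cO_J. \]
Apply $\Psi$, and use $e_{n-d+1}+\dots+e_n=\alpha_{n-d+1}^\vee+2\alpha_{n-d+2}^\vee+\dots+d\,\alpha_n^\vee$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALTV} J. Adams, M. van Leeuwen, P. Trapa, and D. Vogan, Unitary representations of real reductive groups, \emph{Ast\'erisque} 417 (2020).
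\bibitem{AHHP} J. Arroyo, Z. Hamaker, G. Hawkes, and J. Pan, Type C $K$-Stanley symmetric functions and Kra\'skiewicz--Hecke insertion, arXiv:2503.16641.
\bibitem{Brion} M. Brion, Lectures on the geometry of flag varieties, in \emph{Topics in cohomological studies of algebraic varieties}, Birkh\"auser, 2005.
\bibitem{Buch} A. Buch, A Littlewood--Richardson rule for the $K$-theory of Grassmannians, \emph{Acta Math.} 189 (2002).
\bibitem{BCMP1} A. Buch, P.-E. Chaput, L. Mihalcea, and N. Perrin, A Chevalley formula for the equivariant quantum $K$-theory of cominuscule varieties, \emph{Algebr. Geom.} 5 (2018), arXiv:1604.07500.
\bibitem{BCMP2} A. Buch, P.-E. Chaput, L. Mihalcea, and N. Perrin, Projected Gromov--Witten varieties in cominuscule spaces, \emph{Proc. Amer. Math. Soc.} 146 (2018), arXiv:1312.2468.
\bibitem{BCMP3} A. Buch, P.-E. Chaput, L. Mihalcea, and N. Perrin, Positivity of minuscule quantum $K$-theory, arXiv:2205.08630.
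\bibitem{BCP} A. Buch, P.-E. Chaput, and N. Perrin, Seidel and Pieri products in cominuscule quantum $K$-theory, arXiv:2308.05307.
\bibitem{BM} A. Buch and L. Mihalcea, Quantum $K$-theory of Grassmannians, \emph{Duke Math. J.} 156 (2011).
\bibitem{BR} A. Buch and V. Ravikumar, Pieri rules for the $K$-theory of cominuscule Grassmannians, \emph{J. Reine Angew. Math.} 668 (2012).
\bibitem{CP} P.-E. Chaput and N. Perrin, Rationality of some Gromov--Witten varieties and application to quantum $K$-theory, \emph{Commun. Contemp. Math.} 13 (2011).
\bibitem{CM} Y.-C. Chiu and E. Marberg, Expanding $K$-theoretic Schur $Q$-functions, \emph{Algebr. Comb.} 6 (2023), arXiv:2111.08993.
\bibitem{CTY} E. Clifford, H. Thomas, and A. Yong, $K$-theoretic Schubert calculus for $OG(n,2n+1)$ and jeu de taquin for shifted increasing tableaux, \emph{J. Reine Angew. Math.} 690 (2014).
\bibitem{DV} D. Davis and K. Vilonen, Mixed Hodge modules and real groups, arXiv:2202.08797.
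\bibitem{GKM} V. Gorbounov, C. Korff, and L. Mihalcea, Quantum $K$-structure constants and cylindric Grothendieck polynomials for Grassmannians, arXiv:2610.31607.
\bibitem{IN} T. Ikeda and H. Naruse, $K$-theoretic analogues of factorial Schur $P$- and $Q$-functions, \emph{Adv. Math.} 243 (2013).
\bibitem{Kato} S. Kato, Loop structure on equivariant $K$-theory of semi-infinite flag manifolds, \emph{Ann. of Math.} (2025).
\bibitem{Kollar} J. Koll\'ar, Higher direct images of dualizing sheaves II, \emph{Ann. of Math.} 124 (1986).
\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{KW1} J. Koncki and A. Weber, Twisted motivic Chern class and stable envelopes, arXiv:2101.12515.
\bibitem{KW2} J. Koncki and A. Weber, Hecke algebra action on twisted motivic Chern classes and $K$-theoretic stable envelopes, arXiv:2301.12746.
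\bibitem{LLMS} T. Lam, C. Li, L. Mihalcea, and M. Shimozono, A conjectural Peterson isomorphism in $K$-theory, \emph{J. Algebra} 513 (2018).
\bibitem{LSS} T. Lam, A. Schilling, and M. Shimozono, $K$-theory Schubert calculus of the affine Grassmannian, \emph{Compos. Math.} 146 (2010).
\bibitem{LP} C. Lenart and A. Postnikov, Affine Weyl groups in $K$-theory and representation theory, \emph{Int. Math. Res. Not.} (2007).
\bibitem{LM} J. Lewis and E. Marberg, Combinatorial formulas for shifted dual stable Grothendieck polynomials, \emph{Forum Math. Sigma} 12 (2024).
\bibitem{LV} G. Lusztig and D. Vogan, Singularities of closures of $K$-orbits on flag manifolds, \emph{Invent. Math.} 71 (1983).
\bibitem{MO} T. Matsuki and T. \=Oshima, Embeddings of discrete series into principal series, in \emph{The orbit method in representation theory}, Birkh\"auser, 1990.
\bibitem{Vakil} R. Vakil, A geometric Littlewood--Richardson rule, \emph{Ann. of Math.} 164 (2006).
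\bibitem{Wyser} B. Wyser, Symmetric subgroup orbit closures on flag varieties: their equivariant geometry, combinatorics, and connections with degeneracy loci, arXiv:1201.4397.
\end{thebibliography}

\end{document}
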